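# Stability of vacuum for the relativistic Vlasov–Maxwell–Boltzmann system with hard potentials and charged $C^1$ data, and its global Newtonian limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and sharp decay near vacuum for the relativistic Vlasov–Maxwell–Boltzmann system, uniformly in the speed of light $c\ge1$. The result covers all potentials $-2<\gamma\le1$ with bounded angular kernel, including hard spheres. The distribution function needs only one derivative, and the field may be large and charged. We also prove modified scattering, and convergence to the Vlasov–Poisson–Boltzmann system as $c\to\infty$. This convergence is uniform in time and includes the scattering states.

## 1. Introduction

### 1.1 The system

For $v\in\mathbb R^3$ put
$$\Gamma=\Gamma_v=\sqrt{1+|v|^2/c^2},\qquad \hat v=v/\Gamma,\qquad \beta=\hat v/c,\qquad p_v=(c\Gamma,v).$$
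Four-vectors are multiplied with signature $(+,-,-,-)$. For $F=(E,B)$ put
$$L[F]=E+\beta\times B,\qquad T_0=\partial_t+\hat v\cdot\nabla_x,\qquad T_F=T_0+L[F]\cdot\nabla_v .$$
The system is
$$T_Ff=Q(f,f),\tag{1.1}$$
$$\partial_tE=c\nabla\times B-J,\quad \partial_tB=-c\nabla\times E,\quad \nabla\cdot E=\rho,\quad\nabla\cdot B=0,\qquad(\rho,J)=\int(1,\hat v)f\,dv .\tag{1.2}$$

Let $g^2=-(p_v-p_u)^2$ and $r=r(u,v)=g\sqrt{1+g^2/4c^2}$. Thus $r$ is the modulus of the momentum of either particle in the rest frame of the other. The collision operator $Q=Q^+-Q^-$ is
$$Q(h_1,h_2)(v)=\frac1{2\Gamma_v}\int_{\mathbb R^3}\int_{\mathbb S^2}r\,\sigma(g,\vartheta)\big[h_1(u')h_2(v')-h_1(u)h_2(v)\big]\,d\omega\,\frac{du}{\Gamma_u}.$$
The momenta $v',u'$ equal $\pm\frac g2\omega$ in the centre-of-momentum frame, and $\vartheta$ is the scattering angle. This is the operator of [CL].

We assume that $\sigma$ is measurable and that, for some $0<\eta<1$,
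$$0\le\sigma(g,\vartheta)\le\sigma_*(1+g^{\eta-3}).\tag{1.3}$$
This covers $\sigma=g^{\gamma-1}\sigma_0(\vartheta)$ with $\sigma_0$ bounded and $-2<\gamma\le1$. Hard spheres correspond to $\gamma=1$.

Write
$$\tau=1+t,\qquad\tau_-=1+\big|t-|x|/c\big|,\qquad\tau_0=1+t+|x|/c,\qquad\tau_+=1+t+|x|.$$
As in [CL], $\hat Z$ denotes a *translation* $\partial\in\{\partial_0=c^{-1}\partial_t,\ \partial_i=\partial_{x_i}\}$ or one of the *homogeneous* fields
$$S=t\partial_0+\tfrac xc\cdot\nabla_x,\qquad\hat\Omega_i=t\partial_i+\tfrac{x_i}c\partial_0+\Gamma\partial_{v_i},\qquad\hat\Omega_{ij}=x_i\partial_j-x_j\partial_i+v_i\partial_{v_j}-v_j\partial_{v_i}.$$
Dropping the $v$-derivatives gives the fields $Z$.

### 1.2 Previous results

To my knowledge, the best result near vacuum for (1.1)–(1.2) is due to Cao and Li [CL]. They assume that $-2<\gamma\le0$, and that the data have 20 derivatives decaying like $\langle x\rangle^{-1000}\langle v\rangle^{-1000}$ for $f_0$ and $\langle x\rangle^{-1000}$ for $F_0$. For small $f_0$ they prove global existence with
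$$|F|\lesssim\tau_+^{-1}\tau_-^{-1},\qquad\Big|\int\langle v\rangle^5\hat Z^\alpha f\,dv\Big|\lesssim\tau_+^{-3}\quad(|\alpha|\le18),$$
uniformly in $c$. They remark that $\gamma\le1$ can be allowed when $c=1$. They leave modified scattering and the Newtonian limit to future work.

Without collisions and for $c=1$, Wei and Yang [WY] proved sharp decay for $C^1$ distributions and large fields, and Bigorgne [B] proved modified scattering. For the Vlasov–Poisson–Boltzmann system near vacuum see Guo [G] and Duan, Yang and Zhu [DYZ]. Strain [S1] proved a global Newtonian limit for the relativistic Boltzmann equation without fields. Hong and Pankavich [HP] proved convergence of scattering states as $c\to\infty$ for Vlasov equations with short-range potentials, and list the Vlasov–Maxwell case as open.

### 1.3 New results

**Theorem 1 (global stability).** Let $N\ge1$, $M>0$ and $q=40+20N$, and assume (1.3). There are $\epsilon_0,C>0$, depending only on $N,M,\eta,\sigma_*$, such that the following holds for all $c\ge1$ and $\epsilon\le\epsilon_0$.

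Let $f_0\in C^N$ and $F_0\in C^{N+1}$ satisfy $\nabla\cdot E_0=\int f_0\,dv$, $\nabla\cdot B_0=0$ and
$$|\nabla_{x,v}^jf_0|\le\epsilon\langle x\rangle^{-q}\langle v\rangle^{-q}\quad(j\le N),\qquad|\nabla^jF_0|\le M\langle x\rangle^{-2-j}\quad(j\le N+1).$$
Then (1.1)–(1.2) has a global $W^{N,\infty}_{\rm loc}$ solution, and
$$\int\langle v\rangle^5|f|\,dv+\sum_{|\alpha|\le N-1}\Big|\int\langle v\rangle^5\hat Z^\alpha f\,dv\Big|\le\frac{C\epsilon}{\tau_+^3},\tag{1.4}$$
$$|E|\le\frac{C_0M}{\langle ct+|x|\rangle\langle ct-|x|\rangle}+\frac{C\epsilon}{\tau_+\tau_-},\qquad|B|\le\frac{C_0M}{\langle ct+|x|\rangle\langle ct-|x|\rangle}+\frac{C\epsilon}{c\,\tau_+\tau_-},\tag{1.5}$$
where $C_0$ is absolute. If $f_0\ge0$ then $f\ge0$. The solution is unique among locally Lipschitz solutions for which $F$ and $\langle x\rangle^{25}\langle v\rangle^{25}f$ are bounded on bounded time intervals.

Let $D\hat v=\Gamma^{-1}(I-\beta\otimes\beta)$ be the Jacobian matrix of $v\mapsto\hat v$. Define
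$$\Phi(t,v)=\int_0^ts\,D\hat v\,L[F](s,s\hat v,v)\,ds,\qquad f^\sharp(t,y,v)=f\big(t,\,y+t\hat v-\Phi(t,v),\,v\big).$$

**Theorem 2 (modified scattering).** In Theorem 1 we have $|\Phi|\le C\Gamma\log(2+t)$, and there is $f_+(y,v)$ such that, uniformly in $c$,
$$\langle y\rangle^4\langle v\rangle^4\,|f^\sharp(t,y,v)-f_+(y,v)|\le C\epsilon(1+t)^{-\eta/2}.$$

**Theorem 3 (global Newtonian limit).** Fix data as in Theorem 1, and fix $\sigma$ continuous for $g>0$. Let $(f^c,F^c)$ be the solutions. As $c\to\infty$, $f^c$ converges locally uniformly to a global solution $f^\infty$ of the Vlasov–Poisson–Boltzmann system
$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=Q_\infty(f,f),\qquad E=\nabla\Delta^{-1}\rho,\qquad f(0)=f_0.$$
Here $Q_\infty$ is the classical operator with kernel $\frac12|u-v|\,\sigma(|u-v|,\vartheta)$. Theorem 2 holds for $f^\infty$, with $\hat v=v$ and $L=E$, and
$$\sup_{t\ge0}\|f^{c,\sharp}(t)-f^{\infty,\sharp}(t)\|_{L^1\cap L^\infty}+\|f^c_+-f_+^\infty\|_{L^1\cap L^\infty}\longrightarrow0 .$$

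With $N=19$, so that $q=420$, Theorem 1 recovers the result of [CL] quoted above. The improvements are as follows.

1. **Hard potentials.** The range $0<\gamma\le1$ is covered uniformly in $c$, with polynomial weights.
2. **Regularity.** One derivative of $f_0$ and two of $F_0$ suffice, in place of twenty.
3. **Charge.** The field may have a Coulomb tail. By Gauss's law, the decay of $E_0$ assumed in [CL] forces $\iint f_0=0$, so the only nonnegative distribution allowed there is $f_0=0$. Theorem 1 applies, for example, to a small multiple of any nonnegative Schwartz function together with its Coulomb field.
4. **Asymptotics.** Theorems 2 and 3 answer the two questions left in [CL]. With $\sigma=0$, Theorem 3 gives the convergence asked about in [HP], though without a rate.

The bound for $B$ printed in [CL] has an overall factor $1/c$. At $t=0$ that requires $B_0=O(1/c)$, and (1.5) is the form valid for general data. We do not treat $\gamma\le-2$. For $\sigma=0$ and $c=1$, the existence hypotheses of [WY] remain weaker than ours.

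### 1.4 Method

The main new tool is a weight $W$ built from the Lorentz-invariant distance of a free world line to the origin. Unlike $\langle x-t\hat v\rangle$, it is subadditive in collisions, up to a constant. The growth of the hard-sphere collision frequency is integrated along trajectories with a kinetic Morawetz multiplier, of the kind used in [LP]. A second weight, corrected by $\Phi$, gives sharp decay with no loss of derivatives.

The hierarchy that counts homogeneous fields, and the use of the factor $\kappa$ below, come from [B]. The $c$-dependent vector fields come from [CL].

Throughout, $\delta=\eta/(100N)$. Constants in $\lesssim$ never depend on $c$ or $\epsilon$.

## 2. Standard facts

**Covariance.** The operators $\Gamma Q^\pm$ commute with Lorentz transformations of the momenta. Moreover (see [S2])
$$\int Q(f,f)\varphi\,dv=\iiint\frac{r\sigma}{2\Gamma_u\Gamma_v}f(u)f(v)\big(\varphi(v')-\varphi(v)\big)\,d\omega\,du\,dv.\tag{2.1}$$
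The infinitesimal form of covariance is the chain rule of [CL, Theorem 1.2]. With $Y_i=\Gamma\partial_{v_i}$, it reads
$$Y_iQ(h_1,h_2)=Q(Y_ih_1,h_2)+Q(h_1,Y_ih_2)-c^{-1}\beta_iQ(h_1,h_2).\tag{2.2}$$

**Commutation.** On fields we use $\mathcal L_\partial=\partial$, $\mathcal L_S=S+1/c$,
$$\mathcal L_{\Omega_i}F=(\Omega_iE+c^{-1}e_i\times B,\ \Omega_iB-c^{-1}e_i\times E),$$
and $\mathcal L_{\Omega_{ij}}E=\Omega_{ij}E+E_je_i-E_ie_j$, with the same formula for $B$. On distribution functions we replace $S$ by $S+2/c$, which does not affect (1.4).

For a word $\alpha$ write $f_\alpha=\hat Z^\alpha f$ and $F_\alpha=\mathcal L^\alpha F$. Let $H(\alpha)$ be the number of homogeneous letters in $\alpha$.

By Poincaré invariance, each $\hat Z$ other than the scaling commutes with $\Gamma T_0$. It also obeys the Leibniz rule on $\Gamma L[F]\cdot\nabla_vf$ and on $\Gamma Q$ (see [B, §2] and [CL, §§2, 5]). For the scaling, apply $S+3/c$ to the equation. Consequently, if $F$ solves (1.2) with source $f$, then $F_\alpha$ solves it with source $f_\alpha$. Also, if $T_F\tilde f=Q(f,f)$, then
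$$T_F\tilde f_\alpha=-\sum_{\alpha_1\ne\emptyset}L[F_{\alpha_1}]\cdot\nabla_v\tilde f_{\alpha_2}+R_\alpha .\tag{2.3}$$
The sum runs over splittings of $\alpha$ into complementary subwords $\alpha_1,\alpha_2$. The term $R_\alpha$ is a combination, with bounded constant coefficients, of terms $Q(f_{\alpha'},f_{\alpha''})$ where $\alpha',\alpha''$ are subwords of $\alpha$.

**Vector field inequalities.** The definition of $\hat\Omega_i$ gives
$$|\nabla_vh|\lesssim\Gamma^{-1}\Big(\sum_i|\hat\Omega_ih|+\tau_0|\partial h|\Big).\tag{2.4}$$
Let $n=x/|x|$ and $\bar\partial=\nabla_x+n\partial_0$. Klainerman's classical inequalities [K], applied in the variables $(t,x/c)$, give
$$\tau_-|\partial\phi|+\tau_0|\bar\partial\phi|\lesssim\sum_Z|Z\phi|.\tag{2.5}$$

**The Glassey–Strauss formula** ([GS, Theorem 3], with time rescaled by $c$). Let $G$ solve (1.2) with source $h$ and data $G_0=(E_0,B_0)$. Suppose that $T_0h=\nabla_v\cdot P+R$, and put
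$$\mathbf k(\omega,v)=\frac{(-\omega-\beta,\ \omega\times\beta)}{1+\beta\cdot\omega}.$$
Then $G=G^D+G^T+G^S$, where
$$G^D=\frac1{4\pi}\int_{\mathbb S^2}\Big[G_0+ct\Big(\omega\cdot\nabla G_0+(\nabla\times B_0,-\nabla\times E_0)+\int\mathbf k\,h(0)\,dv\Big)\Big](x+ct\omega)\,d\omega,$$
$$G^T=\frac1{4\pi}\iint\frac{\mathbf k\,h}{\Gamma^2(1+\beta\cdot\omega)}\frac{dv\,d\xi}{|\xi-x|^2},\qquad G^S=\frac1{4\pi c}\iint(\mathbf kR-P\cdot\nabla_v\mathbf k)\frac{dv\,d\xi}{|\xi-x|}.$$
In the last two integrals $|\xi-x|\le ct$ and $\omega=(\xi-x)/|\xi-x|$, and $h,P,R$ are evaluated at $(t-|\xi-x|/c,\xi,v)$. This is a linear identity. By mollification it holds for continuous $h,P,R$ that decay in $v$ as they do below.

## 3. The weight

Define the norm $|a|_v=(|a|^2+(a\cdot v)^2/c^2)^{1/2}$. It multiplies the component of $a$ along $v$ by $\Gamma$. Hence $|a|\le|a|_v\le\Gamma|a|$ and $|\hat v|_v=|v|$.

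The quadratic form $X\mapsto(X\cdot p_v)^2/c^2-X\cdot X$ equals $r(u,v)^2$ at $X=p_u$. It is unchanged when a multiple of $p_v$ is added to $X$. Evaluating it at $p_u-(\Gamma_u/\Gamma_v)p_v=(0,\Gamma_u(\hat u-\hat v))$ gives
$$r(u,v)=\Gamma_u|\hat u-\hat v|_v,\qquad\text{so}\qquad|\hat u-\hat v|\le r(u,v)\le\Gamma_u\Gamma_v|\hat u-\hat v|\le2\langle u\rangle\langle v\rangle .\tag{3.1}$$

Set
$$z=x-t\hat v,\qquad d=|z|_v,\qquad\ell=(|x|/c-t)_+,\qquad W=\langle v\rangle+\tau^{-\delta}\big(d+\ell|v|\big).$$
We write $W(v)$ when $(t,x)$ is fixed.

**Lemma 1.**

(a) $\tau_+\lesssim\tau W$ and $\tau_+\lesssim\tau_-W^5$.

(b) We have
$$\int W^{-4}dx\lesssim\tau^{3\delta},\qquad\int W^{-9}dv\lesssim\tau^{-3+3\delta},\qquad\int|\hat u-\hat v|^{\eta-2}W(u)^{-9}du\lesssim\tau^{-1-\eta+2\delta}.$$

(c) In every collision, $W(v)\le3\big(W(v')+W(u')\big)$.

(d) If $W(v')\le W(u')$, then
$$\frac{W(v)}{W(u')}\lesssim\min\Big(1,\ W(v')^7\,\frac{\langle r(v,v')\rangle}{r(u,v)}\Big).$$

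*Proof.* (a) First, $|x|\le|z|+t|v|\le\tau W$. Next, $1-|\beta|\ge1/(2\Gamma^2)$, so
$$\tau_-\ge\tau/(2\Gamma^2)-|z|.\tag{3.2}$$
Thus $\tau\le2W^2\tau_-+2W^3\tau^\delta$, which gives $\tau\lesssim W^4\tau_-$.

(b) The first bound follows from $W\ge1+\tau^{-\delta}|z|$. For the other two, note that
$$W(u)\ge\max\big(\Gamma_u,\ \tau^{1-\delta}|\hat u-x/\tau|\big).$$
Change variables using $du=\Gamma_u^5\,d\hat u$, and rescale $\hat u$ by $\tau^{1-\delta}$.

(c) The kinetic energy $e(r)=c\sqrt{c^2+r^2}-c^2$ is increasing and superadditive. Conservation of energy therefore gives $|v|\le|v'|+|u'|$ in every inertial frame. That is,
$$r(U,v)\le r(U,v')+r(U,u')\quad\text{for every }U.$$
For $\theta>t+\ell$ we have $|x|<c\theta$, so we may choose $U$ with $\hat U=x/\theta$. By (3.1),
$$|x-\theta\hat v|_v=(\theta/\Gamma_U)\,r(U,v).$$
This quantity is thus subadditive in collisions, and it differs from $d(v)$ by at most $(\theta-t)|v|$. Letting $\theta\downarrow t+\ell$ gives
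$$d(v)\le d(v')+d(u')+2\ell(|v'|+|u'|),$$
and (c) follows.

(d) The ratio is at most $6$ by (c). For every $v$,
$$t|v|-\Gamma|x|\le d(v)\le t|v|+\Gamma|x|,\qquad\Gamma\le1+|v|/c.$$
Treating $|x|\le ct$ and $|x|>ct$ separately, we obtain
$$\tau_-|v|-|x|\le\tau^\delta W(v)\lesssim\tau_+\langle v\rangle .$$
Put $\chi=\tau_+/\tau_-$. If $|u'|\ge2\chi$, these bounds give $W(v)/W(u')\lesssim\chi\langle v\rangle/\langle u'\rangle$. If $|u'|<2\chi$, the same inequality holds because its right side is $\gtrsim1$.

By (a), $\chi\lesssim W(v')^5$. By (3.1), $r(u,v)=r(u',v')\le2\langle u'\rangle\langle v'\rangle$. By (3.1) in the rest frame of $v'$, $|v|=r(v,0)\le2\langle r(v,v')\rangle\langle v'\rangle$. Combining these proves (d). ∎

Let $\kappa=1-\beta\cdot n$, with $n=0$ at $x=0$, and define
$$b=\tau^{-1-\delta}+\kappa\,\tau_-^{-1-\delta}+|\hat v|\,\tau_+^{-2}.$$
We have
$$\Gamma^{-2}+|\beta-n|^2\le2\kappa,\tag{3.3}$$
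$$\kappa\tau^{-\delta}\tau_-^{-1}+\kappa\tau^{-2\delta}\tau_-^{-1+\delta}+\sqrt\kappa\,\tau^{-1/2-\delta}\tau_-^{-1+\delta}\lesssim b.\tag{3.4}$$
For the first two terms in (3.4), distinguish $\tau_-\le\tau$ from $\tau_-\ge\tau$. For the third, use the arithmetic–geometric mean inequality.

**Lemma 2.** Let $F$ be locally Lipschitz in $x$, with $|F|\le K\tau_+^{-1}\tau_-^{-1}$. Along every characteristic of $T_F$,
$$\int_0^\infty b\,dt\le C_K,\qquad T_FW\le C_K\,bW\quad\text{for a.e. }t.$$
In particular, $W(t)\lesssim_KW(s)$ along the characteristic whenever $s\le t$.

*Proof.* Since $T_F(t-|x|/c)=\kappa>0$, the first two terms of $b$ have bounded integrals. By (3.3) they dominate $\Gamma^{-1}|L[F]|\lesssim K\sqrt\kappa\,\tau^{-1}\tau_-^{-1}$.

For the third term let $\phi=\frac x{1+|x|}\cdot\frac v{\langle v\rangle}$, so that $|\phi|\le1$. The Jacobian matrix of $x/(1+|x|)$ is at least $(1+|x|)^{-2}I$. Hence
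$$T_F\phi\ge\frac{|\hat v||v|}{\langle v\rangle(1+|x|)^2}-\Gamma^{-1}|L[F]|.$$
Integrating bounds $\int|\hat v|\tau_+^{-2}dt$ over the times when $|v|\ge1$. At the other times the integrand is at most $\tau^{-2}$.

For the second claim, note that $T_0d=0$ and that $\ell$ and $\tau^{-\delta}$ are nonincreasing along characteristics. Since $|D\hat v\,a|_v\le|a|/\Gamma$, we have $|\nabla_vd|\le t/\Gamma+|z|/c$. Also $|z|^2\le(|x|-ct)^2+2ct|x|\kappa$. Therefore $|\nabla_vd|+\ell\lesssim\tau_-+\sqrt\kappa\,\tau_+$.

Using $\sqrt\kappa\lesssim\Gamma\kappa$ and (3.4), we conclude that
$$T_FW\le C_K\big(\Gamma b+\tau^{-1-\delta}+\Gamma\kappa\tau^{-\delta}\tau_-^{-1}\big)\le C_K'\,bW.\qquad∎$$

## 4. The collision estimate

Put $\nu=\tau^{3\delta-\eta}\big(\tau^{-1-\delta}+|\hat v|\tau_+^{-2}\big)$. Then
$$\nu\le\tau^{3\delta-\eta}b,\qquad\nu\le2\tau^{-1-\eta+3\delta}W,\qquad\nu\le2c.\tag{4.1}$$

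**Lemma 3.** Fix $(t,x)$. Let $w=\max(a_1W^{p_1},a_2W^{p_2})$, where $3\le p_i\le q$ and the $a_i>0$ do not depend on $v$. With norms in $L^\infty_v$,
$$w\,|Q^\pm(h_1,h_2)|\lesssim\nu\,\big(\|wh_1\|\,\|W^{25}h_2\|+\|W^{25}h_1\|\,\|wh_2\|\big).$$

*Proof.* Since $r\le2g$ when $g\le1$, (1.3) gives $r\sigma\lesssim r+r^{\eta-2}$. By (3.1) and Lemma 1(a),(b),
$$\mathcal I:=\int\frac{r+r^{\eta-2}}{\Gamma_u\Gamma_v}W(u)^{-11}du\lesssim\tau^{-3+3\delta}\Big(1+|\hat v|\frac{\tau^2}{\tau_+^2}\Big)+\tau^{-1-\eta+2\delta}\lesssim\nu .$$
This proves the bound for $Q^-$.

For $Q^+$ we use a Carleman-type inequality. For $\Psi\ge0$, with $\bar r=r(v,v')$,
$$\iint\Psi\big(v',r(u,v)\big)\,d\omega\frac{du}{\Gamma_u}\le8\pi\int\frac{dv'}{\Gamma_{v'}\,\bar r}\int_{\bar r}^\infty\Psi(v',r)\,dr.\tag{4.2}$$

To prove (4.2) we may take $v=0$, by Lorentz invariance. Then $r=|u|$ and $\bar r=|v'|$. For fixed $u$, the energy $e(\bar r)$ is an affine function of $\omega$ with range $[0,e(r)]$. It is therefore uniformly distributed on that interval. After integration over the direction of $u$, the direction of $v'$ is uniform.

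Now $e(r)=r^2/(1+\Gamma_u)$ and $de(\bar r)=\bar r\,d\bar r/\Gamma_{v'}$. So the left side of (4.2) equals
$$4\pi\int\frac{dv'}{\Gamma_{v'}\bar r}\int_{\bar r}^\infty\Psi(v',r)\Big(1+\big(1+r^2/c^2\big)^{-1/2}\Big)dr,$$
which proves (4.2).

Replace $r\sigma$ by $r+r^{\eta-2}$ in $Q^+$. The map $\omega\mapsto-\omega$ exchanges $u'$ and $v'$, so it suffices to treat the region $W(v')\le W(u')$. There Lemma 1(d) gives
$$\frac{w(v)}{w(u')}\lesssim\Big(\frac{W(v)}{W(u')}\Big)^3\lesssim\min(1,r_*/r)^3,\qquad r_*=W(v')^7\langle\bar r\rangle .$$
Since $\eta<1$,
$$\frac1{\bar r}\int_{\bar r}^\infty(r+r^{\eta-2})\min(1,r_*/r)^3\,dr\lesssim\frac{r_*^2}{\bar r}+\bar r^{\eta-2}\lesssim W(v')^{14}(\bar r+\bar r^{\eta-2}).$$
By (4.2), this region contributes at most $C\|wh_1\|\|W^{25}h_2\|\,\mathcal I$. ∎

Lemmas 1–3 and their proofs remain valid for $c=\infty$. In that case $\Gamma=\kappa=1$, $\beta=\ell=0$, $\tau_-=\tau$, $r=g=|u-v|$ and $e(r)=r^2/2$.

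## 5. The field estimate

**Lemma 4.** In the Glassey–Strauss formula, suppose that $0\le a\le\frac12$ and
$$\langle x\rangle^{-1}|G_0|+|\nabla G_0|+\int\langle v\rangle^3|h(0)|\,dv\le A_0\langle x\rangle^{-3},$$
$$\int\langle v\rangle^3|h|\,dv\le A\tau_+^{a-3},\qquad\int\langle v\rangle^3(|P|+|R|)\,dv\le A\tau_+^{-4}.$$
Then, with absolute constants,
$$|G^D|\lesssim\frac{A_0}{\langle ct+|x|\rangle\langle ct-|x|\rangle}\lesssim\frac{A_0}{\tau_+\tau_-},\qquad|E^T|+c|B^T|+c|G^S|\lesssim\frac A{\tau_+\tau_-^{1-a}}.$$

*Proof.* We have $1+\beta\cdot\omega\ge1/(2\Gamma^2)$ and $|\nabla_v\beta|\lesssim1/(c\Gamma)$. Hence all the kernels are $O(\langle v\rangle^3)$, and the kernel of $B^T$ is $O(\langle v\rangle^3/c)$.

Let $a_\pm=\langle ct\pm|x|\rangle$. Direct integration gives
$$\frac1{4\pi}\int_{\mathbb S^2}\langle x+ct\omega\rangle^{-3}d\omega=\frac2{a_-a_+(a_-+a_+)}.$$
Both $ct$ and $\langle x+ct\omega\rangle$ are at most $a_+$, so the bound on $G^D$ follows.

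Let $\lambda=\tau_-(t,x)$. On the backward cone, the triangle inequality gives
$$1+t-|\xi-x|/c+|\xi|\ge\max(\lambda,|\xi|).$$
It therefore suffices to show, for $j=1,2$, that
$$\int_{\mathbb R^3}\frac{d\xi}{|\xi-x|^j(\lambda+|\xi|)^{5-j-a}}\lesssim\frac{\lambda^{a-1}}{\lambda+|x|}.$$
By scaling we may take $\lambda=1$. The bound then follows by splitting the integral at $|\xi-x|=(1+|x|)/2$. Finally, $\lambda+|x|\ge\tau_+/2$. ∎

## 6. Global bounds for an iteration

Start from $(f^0,F^0)=(0,0)$. Given $(f,F)=(f^m,F^m)$, define $(\tilde f,\tilde F)=(f^{m+1},F^{m+1})$ by
$$T_F\tilde f=Q(f,f),\qquad\tilde F\text{ solves (1.2) with source }\tilde f,\qquad(\tilde f,\tilde F)(0)=(f_0,F_0).$$
By (2.1), $\tilde f$ conserves charge, so the Maxwell constraints propagate.

Put $k_0=q-2N$ and $k=k_0-11N=40+7N$. Define
$$\mu=\tau^{2\delta}\min(W,\tau^{1/2})\in[1,\tau],\qquad w_\alpha=W^{k_0-10|\alpha|}\mu^{-H(\alpha)}.$$
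Each $w_\alpha$ has the form required in Lemma 3, with coefficients $a_i$ that are nonincreasing in $t$.

**Proposition 5.** There are $K=K(N,M)$, $C_1\ge1$ and $\epsilon_0>0$, all independent of $c$, with the following property. Let $\epsilon\le\epsilon_0$ and $\epsilon_1=2C_1\epsilon$. Then every iterate is $C^N$ and satisfies, for $|\alpha|\le N$,
$$|F_\alpha|\le K\tau_+^{-1}\tau_-^{-1+\delta|\alpha|},\qquad w_\alpha|f_\alpha|\le\epsilon_1,\tag{6.1}$$
$$\int\langle v\rangle^5|f_\alpha|\,dv\lesssim\epsilon_1\tau^{\delta H(\alpha)}\tau_+^{-3}.\tag{6.2}$$

*Proof.* Assume the claim up to the iterate $(f,F)$, with $\epsilon_1\le1$. Implicit constants may depend on $K$, but not on $m$ or $\epsilon_1$.

**Step 1: consequences of (6.1).** First,
$$|f_\alpha|\le\epsilon_1\tau^{2N\delta}W^{-k}.\tag{6.3}$$
Each $[Z,\partial]$ is a bounded combination of translations, so a translation in $\alpha$ can be moved to the left. Then (2.5) and Lemma 1(a) give
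$$\begin{aligned}|F_\alpha|&\lesssim W^5\tau_+^{-2+\delta|\alpha|}&&\text{for all }\alpha,\\ |F_\alpha|&\lesssim\tau_+^{-1}\tau_-^{-2+\delta|\alpha|}\lesssim W^{10}\tau_+^{-3+\delta|\alpha|}&&\text{if $\alpha$ contains a translation.}\end{aligned}\tag{6.4}$$

For a subword $\alpha'$ of $\alpha$ we have $w_\alpha\le w_{\alpha'}$. Apply Lemma 3 with $w=w_\alpha$ and with $w=W^k$, and use (4.1) and (6.3). This gives
$$w_\alpha|R_\alpha|\lesssim\epsilon_1^2\,b,\qquad|R_\alpha|\lesssim\epsilon_1^2\tau^{-1-3\eta/4}W^{1-k}.\tag{6.5}$$

Ampère's law gives
$$L[\partial_0F]=(\beta-n)\times\partial_0B+\bar\partial\times B-J/c.$$
Also $\partial_iF=\bar\partial_iF-n_i\partial_0F$, and $|J|/c\le\int|f|\,dv\lesssim\tau_+^{-3+3\delta}$ by Lemma 1. Using (2.5), (3.3) and (3.4), we obtain the null form bound
$$\tau_0\Gamma^{-1}|L[\partial F]|\lesssim\kappa\tau_-^{-2+\delta}+\sqrt\kappa\,\tau^{-1}\tau_-^{-1+\delta}+\tau^{-2+3\delta}\lesssim b.\tag{6.6}$$

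**Step 2: regularity and initial values.** Let $\Lambda_v$ be the boost taking $0$ to $v$. By covariance,
$$\Gamma_vQ(f,f)(v)=Q(f\circ\Lambda_v,f\circ\Lambda_v)(0).$$
By (6.3), all derivatives of $f$ of order at most $N$ are $O(\langle v\rangle^{-k})$, locally uniformly in $(t,x)$. We may therefore differentiate $N$ times under the integral sign. So $Q(f,f)\in C^N$, and $\tilde f\in C^N$ by the method of characteristics.

At $t=0$ we have $\langle v\rangle+|x|\le W\le3\langle x\rangle\langle v\rangle$. We claim that at $t=0$, uniformly in $m$,
$$|\partial^jY^l\tilde f|\lesssim\epsilon W^{N-q}\quad(j+l\le N),\qquad|\partial^j\tilde F|\le(C_NM+C\epsilon)\langle x\rangle^{-2-j}\quad(j\le N+1).$$
In the second bound at most $N$ of the derivatives are $\partial_0$, and $C_N$ depends only on $N$.

We induct on the number of derivatives $\partial_0$, for all iterates at once. If there are none, the claim follows from the hypotheses on the data. To add one, use Maxwell's equations and
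$$\partial_0\tilde f=-\beta\cdot\nabla_x\tilde f-c^{-1}\Gamma^{-1}L[F]\cdot Y\tilde f+c^{-1}Q(f,f).$$
All $Y$-derivatives of $\beta$ and $\Gamma^{-1}$ are bounded. The collision term loses no weight, by (2.2), Lemma 3 and $\nu\le2c$. This proves the claim.

Written in terms of $\partial$ and $Y$, each $\hat Z$ has coefficients of size $O(W)$ at $t=0$, with bounded derivatives. Hence, at $t=0$,
$$|\tilde f_\alpha|\lesssim\epsilon W^{-k_0},\qquad\langle x\rangle^2|\tilde F_\alpha|+\langle x\rangle^3|\nabla\tilde F_\alpha|\le C_NM+C\epsilon .\tag{6.7}$$

**Step 3: the weighted bound for $\tilde f$.** Let $\mathcal E=\sum_{|\alpha|\le N}w_\alpha|\tilde f_\alpha|$. Consider a term of (2.3) with $j=|\alpha_1|\ge1$. By (2.4) and $\mu\le\tau_0$,
$$w_\alpha|L[F_{\alpha_1}]\cdot\nabla_v\tilde f_{\alpha_2}|\lesssim\Theta\,\mathcal E,\qquad\Theta=\Gamma^{-1}\tau_0\,\mu^{-H(\alpha_1)}W^{-10(j-1)}|L[F_{\alpha_1}]| .$$
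We check that $\Theta\lesssim b$ in each case.

- If $j=1$ and $\alpha_1$ is a translation, this is (6.6).
- If $j=1$ and $\alpha_1$ is homogeneous, use $\mu^{-1}\le\tau^{-2\delta}(\Gamma^{-1}+\tau^{-1/2})$. Then (3.3) and (3.4) give $\Theta\lesssim\tau^{-2\delta}\tau_-^{-1+\delta}(\kappa+\sqrt\kappa\,\tau^{-1/2})\lesssim b$.
- If $j\ge2$ and $H(\alpha_1)=j$, then (6.4) gives $\Theta\lesssim\tau^{-1+j\delta}\tau^{-2j\delta}\le b$.
- If $j\ge2$ and $\alpha_1$ contains a translation, then (6.4) gives $\Theta\lesssim\tau^{-2+N\delta}\le b$.

Lemma 2 gives $T_Fw_\alpha\le Cb\,w_\alpha$. With (6.5) we obtain $T_F\mathcal E\le Cb(\mathcal E+\epsilon_1^2)$. Gronwall's inequality along characteristics and (6.7) yield
$$\mathcal E\le C_1(\epsilon+\epsilon_1^2).$$
This defines $C_1$. For small $\epsilon$ we get $\mathcal E\le\epsilon_1$. In particular, $\tilde f$ satisfies (6.3).

**Step 4: the corrected weight.** Define $\Phi$ from $F$ as in §1.3, and let $y=z+\Phi(t,v)$. On the ray $x=t\hat v$, (3.2) gives
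$$|F|\lesssim\Gamma^2\tau^{-2},\qquad|\nabla F|\lesssim\Gamma^4\tau^{-3+\delta}.$$
Hence
$$|\Phi|\lesssim\Gamma\log(2+t),\qquad|\nabla_v\Phi|\lesssim\Gamma^4\tau^\delta,\qquad\langle y\rangle\lesssim\tau^\delta W.\tag{6.8}$$

The function $W(t,\cdot,v)$ is convex and is minimal at $t\hat v$. So it is at most $W(t,x,v)$ on the segment from $t\hat v$ to $x$. The mean value theorem and (6.4) give
$$\Delta:=t\,D\hat v\,\big(L[F](t,x,v)-L[F](t,t\hat v,v)\big)=O(W^{11}\tau^{-2+2\delta}).\tag{6.9}$$
Therefore
$$T_Fy=-\Delta+L[F]\cdot\nabla_v\Phi=O(W^{11}\tau^{-2+2\delta}).$$

Insert (2.4) and (6.3)–(6.5) into (2.3). This gives
$$\big|T_F(\langle y\rangle^4\tilde f_\alpha)\big|\lesssim\epsilon_1\tau^{-1-\eta/2}W^{14-k}+W^5\sum_{H(\alpha_1)=|\alpha_1|\ge1}\tau^{-1+\delta|\alpha_1|}\langle y\rangle^4|\partial\tilde f_{\alpha_2}| .$$
The word $\partial\alpha_2$ has length at most $N$ and has $H(\alpha)-|\alpha_1|$ homogeneous letters. The sum is empty when $H(\alpha)=0$. Integrate along characteristics, use $W(t)\lesssim W(s)$ for $s\le t$, and induct on $H(\alpha)$. We obtain
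$$\langle y\rangle^4|\tilde f_\alpha|\lesssim\epsilon_1\tau^{\delta H(\alpha)}W^{14+5H(\alpha)-k}\le\epsilon_1\tau^{\delta H(\alpha)}W^{-18}.\tag{6.10}$$

We claim that
$$\int\langle y\rangle^{-4}W^{-10}dv\lesssim\tau^{-3}.$$
For bounded $t$ this follows from Lemma 1(b). The same lemma handles the region $\langle v\rangle\ge\tau^{3\delta}$, where $W^{-10}\le\tau^{-3\delta}W^{-9}$.

The remaining region is a ball in the variable $\hat v$. Since $|(D\hat v)^{-1}|\le\Gamma^3$, (6.8) shows that $\hat v\mapsto\Phi$ has Lipschitz constant $O(\tau^{22\delta})$ on this ball. That is at most $t/2$ for large $t$. So $\hat v\mapsto y$ expands distances by a factor at least $t/2$. Changing variables, with $dv=\Gamma^5d\hat v$, proves the claim.

The claim, (6.10) and $W^{-3}\lesssim\tau^3\tau_+^{-3}$ give (6.2) for $\tilde f$.

**Step 5: the field.** Substitute $\xi=x+ct\xi'$ in the Glassey–Strauss formula for $\tilde F$. Differentiating under the integral sign shows that $\tilde F\in C^N$.

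Since $\nabla_v\cdot L=0$, equation (2.3) reads
$$T_0\tilde f_\alpha=\nabla_v\cdot P+R_\alpha,\qquad P=-\sum L[F_{\alpha_1}]\tilde f_{\alpha_2},$$
where now $\alpha_1$ may be empty. By (6.3)–(6.5),
$$|P|+|R_\alpha|\lesssim\epsilon_1\tau^{-1-3\eta/4}W^{5-k}.$$
Lemma 1 then gives $\int\langle v\rangle^3(|P|+|R_\alpha|)\,dv\lesssim\epsilon_1\tau_+^{-4}$.

Apply Lemma 4 with $a=\delta|\alpha|$, using (6.2) and (6.7). It gives
$$|\tilde F_\alpha|\le(C_N'M+C\epsilon_1)\,\tau_+^{-1}\tau_-^{-1+\delta|\alpha|},$$
where $C_N'$ depends only on $N$. Choose $K=2C_N'M$, then $C_1$ as in Step 3, and finally $\epsilon_0$ small. This closes the induction. ∎

## 7. Proof of Theorem 1

**Existence.** Fix $c$ and $T$. In this paragraph and the next two, constants may depend on them. For $m\ge1$ the differences $h^m=f^{m+1}-f^m$ and $G^m=F^{m+1}-F^m$ have zero data, and
$$T_{F^m}h^m=-L[G^{m-1}]\cdot\nabla_vf^m+Q(h^{m-1},f^m)+Q(f^{m-1},h^{m-1}).$$
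Let $a_m(t)=\|W^{25}h^m(t)\|_\infty$ and $e_m(t)=\|G^m(t)\|_\infty$. By (2.4) and (6.3), $W^{25}\nabla_vf^m$ is bounded on $[0,T]$. Lemmas 2 and 3, with $\nu\le2c$, give
$$a_m(t)\le C\int_0^t(a_{m-1}+e_{m-1})\,ds.$$
The Glassey–Strauss formula, with $P=-L[F^m]h^m-L[G^{m-1}]f^m$, gives
$$e_m(t)\le C\int_0^t(a_m+a_{m-1}+e_{m-1})\,ds.$$
Hence $a_m+e_m\le C(Ct)^m/m!$, and the iterates converge to a solution.

The iterates are bounded in $W^{N,\infty}_{\rm loc}$. So (6.1) and (6.2) pass to the limit, as does (2.3) for $|\alpha|\le N-1$. Lemma 4 with $a=0$ gives (1.5), and (6.2) bounds the first term of (1.4).

**Uniqueness.** Apply the same estimates to the difference between our solution and another one. Transport along the field $F'$ of the other solution, so that $\nabla_v$ falls only on ours. Since $F'$ is bounded and $|\nabla_vW|\le CW$ on $[0,T]$, we have $T_{F'}W\le CW$. This replaces Lemma 2, and Gronwall's inequality shows that the difference vanishes.

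**Positivity.** Write $Q^-(f,f)=\lambda f$, where $\lambda$ is bounded, and let $f_-=\max(-f,0)$. Then
$$Q^+(f,f)\ge-Q^+(f_-,|f|)-Q^+(|f|,f_-).$$
If $f_0\ge0$, Duhamel's formula and Lemma 3 give $\|W^{25}f_-(t)\|_\infty\le C\int_0^t\|W^{25}f_-\|_\infty\,ds$. So $f_-=0$.

**Averages of derivatives.** Constants are again independent of $c$. We follow the idea of [B] and compare velocity averages with spatial averages. Let $|\alpha|\le N-1$ and $\mathcal D=\nabla_v+tD\hat v\,\nabla_x$. The identity
$$\Gamma\mathcal D_j=\hat\Omega_j-\beta_jS-\frac{z_j}c\partial_0+\frac{\beta_j}c\,z\cdot\nabla_x$$
and (6.3) give
$$|\mathcal Df_\alpha|\lesssim\epsilon\,\tau^{3N\delta}W^{1-k}.\tag{7.1}$$

Let $A(t,v)=\int f_\alpha\,dx$. Integrate (2.3) in $x$, write $\nabla_v=\mathcal D-tD\hat v\,\nabla_x$, and integrate by parts. With $\alpha_1$ possibly empty,
$$|\partial_tA|\lesssim\int\Big(|R_\alpha|+\sum\big(|F_{\alpha_1}||\mathcal Df_{\alpha_2}|+t|\nabla F_{\alpha_1}||f_{\alpha_2}|\big)\Big)dx\lesssim\epsilon\,\tau^{-1-\eta/2}\langle v\rangle^{14-k}.$$
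Here we used (6.3)–(6.5), (7.1) and Lemma 1(b). Thus $|A|\lesssim\epsilon\langle v\rangle^{14-k}$.

For $t\le1$, (1.4) follows from (6.2). Fix $t\ge1$. For $\zeta=\hat v$ define
$$\Psi(z,\zeta)=\Gamma^5\langle v\rangle^5f_\alpha(t,z+t\hat v,v),$$
and set $\Psi=0$ for $|\zeta|\ge c$. Then $\Psi$ is Lipschitz, and
$$t^3\int\langle v\rangle^5f_\alpha(t,x,v)\,dv=\int\Psi\Big(z,\frac{x-z}t\Big)dz.$$
By (7.1),
$$|\nabla_\zeta\Psi|\lesssim\epsilon\,\tau^{3N\delta}\big(\langle\zeta\rangle+\tau^{-\delta}|z|\big)^{-8}.$$

The bound on $A$ gives $|\int\Psi(z,x/t)\,dz|\lesssim\epsilon\langle x/t\rangle^{-3}$. For $\zeta$ between $x/t$ and $(x-z)/t$ we have $\langle x/t\rangle\lesssim\langle\zeta\rangle+\tau^{-\delta}|z|$. So replacing $(x-z)/t$ by $x/t$ costs at most
$$C\epsilon\,\tau^{3N\delta}\langle x/t\rangle^{-3}\int\frac{|z|}t\big(1+\tau^{-\delta}|z|\big)^{-5}dz\lesssim\epsilon\langle x/t\rangle^{-3}.$$
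Since $t\langle x/t\rangle\gtrsim\tau_+$, this proves (1.4). ∎

## 8. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** The bounds (6.8) and (6.9) use only (6.1), so they hold for the solution. At $x=y+t\hat v-\Phi$ we have
$$\partial_tf^\sharp=Q(f,f)-L[F]\cdot\mathcal Df+\Delta\cdot\nabla_xf .$$
By (6.3)–(6.5), (6.9) and (7.1), the right side is $O(\epsilon\tau^{-1-3\eta/4}W^{11-k})$. With (6.8) this gives
$$\langle y\rangle^4\langle v\rangle^4|\partial_tf^\sharp|\lesssim\epsilon\,\tau^{-1-\eta/2}.\tag{8.1}$$
Integrating in $t$ proves the theorem. ∎

**Proof of Theorem 3.**

*Compactness.* By (6.1), (6.3) and (2.4),
$$|f^c|\lesssim\epsilon W^{-k},\qquad|\nabla_{x,v}f^c|\lesssim\epsilon\tau^2W^{1-k},\qquad\tau_+\tau_-|F^c|+|\nabla_xF^c|\lesssim1.\tag{8.2}$$
By (1.1) and (6.5), $\partial_tf^c$ is also locally bounded, uniformly in $c$. So every sequence $c\to\infty$ has a subsequence along which $f^c$ converges locally uniformly to some $f^\infty$.

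*The field.* Fix $t>0$ and $x$. By Lemma 4, the terms $F^D$, $F^S$ and $B^T$ tend to $0$. By dominated convergence,
$$E^T\to-\frac1{4\pi}\int\frac{\omega\,\rho^\infty(t,\xi)}{|\xi-x|^2}\,d\xi=\nabla\Delta^{-1}\rho^\infty=:E^\infty .$$
Thus $F^c(t)\to(E^\infty(t),0)$. By (8.2), the convergence is bounded and locally uniform in $x$.

*The collision term.* For $u\ne v$, the integrand of (2.1) converges to its classical counterpart. By (3.1) and $|(D\hat v)^{-1}|\le\Gamma^3$,
$$(\langle u\rangle\langle v\rangle)^{-3}|u-v|\le r\le2\langle u\rangle\langle v\rangle.$$
Hence $r\sigma\lesssim(\langle u\rangle\langle v\rangle)^6(1+|u-v|^{\eta-2})$, and dominated convergence applies. So $f^\infty$ solves the Vlasov–Poisson–Boltzmann system, and it satisfies (8.2) with $c=\infty$.

*Uniqueness of the limit.* Let $f_1,f_2$ be two such limits, and put
$$a(t)=\sup_{s\le t}\|W^{25}(f_1-f_2)(s)\|_\infty.$$
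On $[0,T]$ their fields differ by at most $C_Ta(t)$. Use the difference equation of §7, together with Lemmas 2 and 3 for $c=\infty$ and the bound $\nu\le b$. This gives
$$a(t)\le C_T\int_0^ta(s)\,ds+C\epsilon\,a(t),$$
with $C$ independent of $T$. For small $\epsilon_0$ the last term is absorbed, so $a=0$. Hence the whole family $f^c$ converges.

*Uniformity in time.* The convergence of the fields gives $\Phi^c\to\Phi^\infty$ locally uniformly. So $f^{c,\sharp}\to f^{\infty,\sharp}$ locally uniformly. The integrated form of (8.1) passes to the limit, which proves Theorem 2 for $f^\infty$.

By (8.1), all the profiles are $O(\epsilon\langle y\rangle^{-4}\langle v\rangle^{-4})$. They therefore converge in $L^1\cap L^\infty$, uniformly on each interval $[0,T]$. For $T\le t\le\infty$, where $t=\infty$ denotes the scattering states, (8.1) gives
$$\|f^{c,\sharp}(t)-f^{\infty,\sharp}(t)\|_{L^1\cap L^\infty}\le\|f^{c,\sharp}(T)-f^{\infty,\sharp}(T)\|_{L^1\cap L^\infty}+C\epsilon(1+T)^{-\eta/2}.$$
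Let $c\to\infty$ and then $T\to\infty$. ∎
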